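\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\Z}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\wt}{\widetilde}

\title[Entropy solutions of $2\times2$ systems need not be $BV$]{Entropy Solutions of Genuinely Nonlinear $2\times 2$ Systems of Conservation Laws Need Not Be $BV$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth, strictly hyperbolic, genuinely nonlinear $2\times2$ system with a uniformly convex entropy and a compact invariant region, for which the $BV$ theory breaks down. For a suitable smooth, arbitrarily small perturbation of a single shock, no entropy solution belongs to $BV_{loc}$ as a function of $(t,x)$: the total variation blows up in finite time, faster than any prescribed rate. For a second, Lipschitz, initial datum the total variation blows up although all shocks are uniformly stable. In both cases the solution is unique among all entropy solutions up to the blow-up time, so it is the vanishing viscosity limit.
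\end{abstract}

\maketitle

\section{Introduction}

This paper concerns large solutions of a system of two conservation laws
\begin{equation}\label{eq:sys}
\partial_tU+\partial_xf(U)=0,\qquad U=(u,v)\in\K,
\end{equation}
where $\K\subset\R^2$ is compact and convex and $f$ is smooth near $\K$. The matrix $Df$ has real eigenvalues $\lambda_1<\lambda_2$ with eigenvectors $r_1,r_2$, and both fields are genuinely nonlinear: $r_i\cdot\nabla\lambda_i\ne0$. Entropy solutions are those which dissipate every smooth convex entropy.

Suppose that there is a uniformly convex entropy, and that $\K$ is invariant for
\begin{equation}\label{eq:visc}
\partial_tU^\nu+\partial_xf(U^\nu)=\nu\,\partial_{xx}U^\nu .
\end{equation}
By DiPerna's theorem \cite{DiP83}, \cite[Chapter 9]{Ser00}, for every datum with values in $\K$ a subsequence of $U^\nu$ converges in $\mathbf L^1_{loc}$ to an entropy solution. The proof gives no estimate on derivatives, and leaves two questions.
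\begin{enumerate}
\item[(Q1)] Do entropy solutions belong to $BV_{loc}((0,\infty)\times\R)$, at least when the datum is $BV$?
\item[(Q2)] Does the total variation in $x$ of a solution with $BV$ datum remain finite, at least when all its shocks are stable?
\end{enumerate}
We show that both answers are negative.

\subsection{Related literature}
Both properties hold for convex scalar laws and for systems with data of small variation \cite{Gli65}. For genuinely nonlinear $2\times2$ systems, data of small oscillation produce solutions which are locally $BV$ at all positive times \cite{GL70}, \cite{BCM10}. For large data, Ancona, Marconi and Talamini \cite{AMT25} proved that entropy solutions have vanishing mean oscillation outside a set of dimension at most one; see \cite{Tal25}, \cite{Tal26} for time regularity and traces. They motivate the search for such a $BV$-like structure by the expectation that actual $BV$ bounds fail. We confirm this expectation within their setting.

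Finite time blow-up was found by Jenssen \cite{Jen00} for $3\times3$ systems; see also \cite{BJ01}, \cite{YS05}. Jenssen's system has no strictly convex entropy, and Bressan \cite[Open Problem 1]{Bre23} asks whether the variation can blow up when such an entropy exists. For two equations, Tsikkou \cite{Tsi10} gave an example violating Glimm's estimate. Bressan, Chen and Zhang \cite{BCZ18} obtained blow-up for approximate solutions of the $p$-system, with errors in the wave speeds. Krupa \cite{Kr24} built non-unique weak solutions of a genuinely nonlinear $2\times 2$ system with infinite variation, which do not satisfy an entropy inequality. His solutions in \cite{Kr26} satisfy one entropy inequality, but that system is not genuinely nonlinear.

The local theory of large $BV$ solutions \cite{Sch91}, \cite{BC95} relies on Majda's stability condition \cite{Maj83}. For a Lax shock with left and right states $U^-,U^+$, it asks that the \emph{Majda determinant}
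\[
\det\big(U^+-U^-,\,r_2(U^+)\big)\quad\text{(first family)},\qquad \det\big(U^+-U^-,\,r_1(U^-)\big)\quad\text{(second family)}
\]
be nonzero. We call such shocks \emph{stable}.

\subsection{Contributions of the present paper}
One system, constructed in Section \ref{sec:system}, serves for both questions.

\begin{prop}\label{prop:system}
The flux $f$ and the rectangle $\K$ defined in Section \ref{sec:flux} have the following properties.
\begin{enumerate}
\item $\lambda_1\le 1/8$ and $\lambda_2\ge1/4$ on $\K$, and both fields are genuinely nonlinear.
\item There is a uniformly convex entropy on $\K$.
\item $\K$ is invariant for \eqref{eq:visc}, and it is a rectangle also in Riemann coordinates.
\end{enumerate}
\end{prop}

Our main result answers (Q1).

\begin{thm}\label{thm:A}
The system of Proposition \ref{prop:system} has a Lax shock $(U^-,U^+)$ with the following property. Let $T,\delta>0$, $N\in\mathbb N$, and let $\Theta:[0,T)\to\R$ be locally bounded. Then there is $\varphi\in C^\infty_c(\R;\R^2)$ with $\|\varphi\|_{C^N}\le\delta$ such that, for the datum
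\[
U_0(x)=U^-+\varphi(x)\quad(x<0),\qquad U_0(x)=U^+\quad(x>0):
\]
\begin{enumerate}
\item there is exactly one entropy solution $U$ on $[0,T]\times\R$;
\item $\TV U(t)<\infty$ for $t<T$, and $\TV U(t)\ge\Theta(t)$ for all $t<T$ close to $T$;
\item $U$ has a global continuation with $\TV U(t)=\infty$ for every $t\ge T$.
\end{enumerate}
In particular, for $\Theta(t)=1/(T-t)$, no entropy solution with datum $U_0$ is in $BV_{loc}((0,\infty)\times\R)$.
\end{thm}

The shock $(U^-,U^+)$ is not stable. The next theorem, which answers (Q2), shows that the variation can blow up without any such degeneracy.

\begin{thm}\label{thm:B}
For the system of Proposition \ref{prop:system} there are $T>0$ and a Lipschitz datum, locally constant outside a bounded interval, such that:
\begin{enumerate}
\item there is exactly one entropy solution $U$ on $[0,T]\times\R$;
\item up to any time $t<T$, $U$ is locally Lipschitz outside finitely many Lax shocks, and their Majda determinants are bounded away from zero uniformly in $t$;
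\item $\TV U(t)$ is comparable to $\log\frac1{T-t}$ as $t\uparrow T$, and $U(T,\cdot)$ has no right limit at $x=0$. Hence $U(T,\cdot)$ has infinite $p$-variation for every $p<\infty$.
\end{enumerate}
\end{thm}

Uniqueness is proved with no assumption of bounded variation or of traces. Together with DiPerna's theorem it gives the following.

\begin{coro}
For the data of Theorems \ref{thm:A} and \ref{thm:B}, the whole family of solutions of \eqref{eq:visc} converges to $U$ in $\mathbf L^1_{loc}([0,T]\times\R)$. In particular it admits no bound on the total variation which is uniform in $\nu$ and in $t\le T$.
\end{coro}

In both examples a large 1-shock acts as a source of 2-waves. In Theorem \ref{thm:A} its speed depends on the \emph{direction} of the perturbation of the left state and not on its size. A very flat perturbation can therefore make the shock emit a signal of Weierstrass type, each frequency of which adds a fixed amount of variation. In Theorem \ref{thm:B} the emitted 2-shocks amplify the 1-waves which later reach the large shock and cause the next emission. The amplification is strong enough to sustain a self-similar cycle from Lipschitz data.

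Self-similar interaction patterns go back to \cite{Jen00}, \cite{BCZ18}. Amplification by shocks in triangular systems, with one linearly degenerate field, appears in \cite{BCGJ}. Comparison with a solution whose shock is displaced is an idea of DiPerna \cite{DiP79}, developed in \cite{LV11}; we use a version of $\mathbf L^1$ type. Our flux is designed for the purpose, and the results say nothing about the $p$-system. We do not claim uniqueness after time $T$.

Section \ref{sec:prelim} recalls some standard facts and Section \ref{sec:system} builds the system. Section \ref{sec:front} shows that an arbitrary entropy solution keeps a single large shock. Theorems \ref{thm:A} and \ref{thm:B} are proved in Sections \ref{sec:A} and \ref{sec:B}.

\section{Preliminaries About Entropy Solutions}\label{sec:prelim}

\begin{defi}
A measurable $U:(0,T)\times\R\to\K$ is an \emph{entropy solution} with datum $U_0$ if
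\[
\iint\big(\eta(U)\phi_t+q(U)\phi_x\big)\,dx\,dt+\int\eta(U_0)\phi(0,x)\,dx\ge0
\]
for all $0\le\phi\in C^1_c([0,T)\times\R)$ and all smooth pairs $(\eta,q)$ on $\K$ with $\eta$ convex and $\nabla q=\nabla\eta\,Df$.
\end{defi}

We take the representative which is weakly continuous in time. If $\wt U$ agrees on $[0,t_0]$ with a solution $U\in C([0,T];\mathbf L^1_{loc})$, then $\wt U$ is an entropy solution for $t\ge t_0$ with datum $U(t_0)$. To prove uniqueness it is thus enough to extend the agreement beyond any $t_0<T$. We use four known facts.

\smallskip
\noindent\textbf{(P1) Relative entropy} \cite[Chapter 5]{Daf16}. Let $\eta$ be uniformly convex, and set
\[
\eta(U|\bar U)=\eta(U)-\eta(\bar U)-\nabla\eta(\bar U)(U-\bar U),\quad q(U;\bar U)=q(U)-q(\bar U)-\nabla\eta(\bar U)(f(U)-f(\bar U)).
\]
If $U$ is an entropy solution and $\bar U$ a Lipschitz solution, then $\partial_t\eta(U|\bar U)+\partial_xq(U;\bar U)\le C\eta(U|\bar U)$. In particular Lipschitz solutions are unique.

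\smallskip
\noindent\textbf{(P2) Scalar laws.} Let $H$ be smooth with $H''\ne0$. A bounded Kru\v zkov solution of $u_t+H(u)_x=0$ on one side of a Lipschitz curve $x=X(t)$ has a strong $\mathbf L^1$ trace on it \cite{Vas01}. If $\inf H'>\sup X'$, the problem in $\{x>X(t)\}$ with given datum and trace has a unique solution, which obeys the maximum principle \cite{Kru70}, \cite{BLN79}. For continuous data, the extremal backward characteristics from $(t,x)$ are segments. They carry the values $u(t,x\pm)$ back to the boundary, and they do not cross \cite[Chapter 11]{Daf16}.

\smallskip
\noindent\textbf{(P3) Variable parameters.} Suppose that $\partial_tE(U,\xi)+\partial_xQ(U,\xi)\le0$ for every constant $\xi$ in an interval, with $E,Q$ Lipschitz, and that $Q_\xi=\lambda(U,\xi)E_\xi$ with $\lambda$ continuous. Then for a Lipschitz function $\bar\xi(t,x)$ with values in that interval,
\[
\partial_tE(U,\bar\xi)+\partial_xQ(U,\bar\xi)\le C\,|\bar\xi_t+\lambda(U,\bar\xi)\bar\xi_x| .
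\]
To see this, test with $\phi(t,x)\rho(\xi-\bar\xi(t,x))$, where $\rho$ is a mollifier, integrate in $\xi$, and let $\rho$ concentrate.

\smallskip
\noindent\textbf{(P4) Lax's formula} \cite{Lax71}. Along a curve $U(\tau)$ with $f(U)-f(U_0)=s(\tau)(U-U_0)$,
\[
\tfrac{d}{d\tau}\big[q(U)-q(U_0)-s\,(\eta(U)-\eta(U_0))\big]=s'\,\eta(U_0|U).
\]
So a shock dissipates every convex entropy if such a curve runs from its left state to its right state with decreasing speed, or from its right state to its left state with increasing speed.

\smallskip
Finally, let $E$ be a bounded density with flux $Q$ on $\{x>X(t)\}$. By the \emph{inflow} of $E$ we mean a weak$^*$ limit, as $y\downarrow0$, of $y^{-1}\int_0^y(Q-X'E)(t,X(t)+z)\,dz$. It is the boundary term which appears when an inequality for $\partial_tE+\partial_xQ$ is integrated over $\{x>X(t)\}$.

\section{The System and Its Entropies}\label{sec:system}

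The system will be triangular at each state: $u$ evolves by itself when $v$ is near $0$, and $v$ evolves by itself when it is very negative.

\subsection{Construction of the flux}\label{sec:flux}
Fix $\ell=10^5$.

\textbf{1.} Choose a smooth $F:\R\to\R$, with $c\doteq F'$, such that for some $\kappa_0>0$
\[
F''\ge\kappa_0(1+|u|)^{-3/2},\quad c>\tfrac12,\quad c(0)=1,\quad c(1)=4,\quad F(1)=0,\quad \sigma\doteq-F(0)\in(1,\tfrac{11}{10}).
\]
Let $c(u_0)=3.9$, fix $u_1\in(u_0,1)$ and set $J=[u_1,1]$. Choose a smooth nondecreasing $\psi$ which equals $1$ on $(-\infty,u_0]$, is convex on $(-\infty,1]$, affine on $J$, and concave on $[1,\infty)$. We also require that
\[
g(u)\doteq20-\int_{-\infty}^uc\,\psi'\qquad\text{satisfy}\qquad g(1)=\tfrac14,\quad g\ge\tfrac15 .
\]
Then $1+\frac{19.75}{4}\le\psi(1)\le1+\frac{19.75}{3.9}$. Hence $1\le\psi\le7$, $\psi'(1)>4$, and
\begin{equation}\label{eq:A}
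P_-\doteq\sigma\psi(0)+g(0),\quad P_+\doteq\sigma\psi(1)+g(1),\quad A\doteq P_-/P_+\qquad\text{satisfy}\qquad 3<A<4 .
\end{equation}

\textbf{2.} Let $0<\eps\le1/(10\ell)$; its value is fixed in Section \ref{sec:B}. Set
\[
a=\frac v{\psi(u)},\qquad G_1(u,v)=-g(u)\,a-\frac\eps2a^2,\qquad G_0(v)=30\Big(1+\frac v\ell\Big)\Big(1-\frac{2v}\ell\Big).
\]
Let $\vartheta$ be smooth and convex with $\vartheta(z)=|z|$ for $|z|\ge1$, and define a smoothed minimum
\[
G=\tfrac12\big(G_0+G_1-\vartheta(G_0-G_1)\big).
\]
For $-\ell\le v\le0$ both $G_0$ and $G_1$ are strictly concave in $v$, and $-20\le\partial_vG_1\le-1/70$. The derivative $G_0'$ decreases from $90/\ell$ at $-\ell$, vanishes at $-\ell/4$, and equals $-15/\ell$ at $-\ell/8$. Since $G_v$ is a convex combination of $G_0'$ and $\partial_vG_1$, we get
\begin{equation}\label{eq:G1}
G_{vv}<0,\qquad -20\le G_v\le\frac{90}\ell,\qquad G_v\le-\frac{15}\ell\quad\text{for }v\ge-\frac\ell8 .
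\end{equation}
For $v\le-\ell/8$ we have $G_1\ge\ell/560>35$ and $G_0<34$. On $\Z\doteq\{-1\le a\le0\}$ we have $G_1\le20$ and $G_0\ge30$. Therefore
\begin{equation}\label{eq:G2}
G=G_0\ \text{ for }v\le-\ell/8,\qquad G=G_1\ \text{ on }\Z,\qquad G(u,-\ell)=G(u,0)=0 .
\end{equation}

\textbf{3.} Let $n(v)$ be smooth and nonincreasing, with $n=1$ for $v\le-\ell/2$ and $n=0$ for $v\ge-\ell/6$. Consider the solution of
\begin{equation}\label{eq:ode}
\big(c(u)-G_0'(v)\big)\,\frac{du}{dv}=F(\ell)\,n'(v),\qquad u(-\ell)=\ell .
\end{equation}
It is nonincreasing, and $F(u(-\ell/6))=\int G_0'\,u'\,dv$. This number is negative if $n'$ is supported in $(-\ell/2,-\ell/4)$, and positive if it is supported in $(-\ell/4,-\ell/6)$. Taking a convex combination of two such functions, we fix $n$ so that $u(-\ell/6)=1$.

\textbf{4.} Let $\zeta\in C_c^\infty(-1,1)$ equal $1$ on $[-\frac12,\frac12]$. For $R>4\ell$ large, define
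\[
f=(f_1,G),\qquad f_1(u,v)=F(u)-F(\ell)\,\zeta(u/R)\,n(v),\qquad\K=[-R,R]\times[-\ell,0].
\]
We write $\K^+=\K\cap\{v\ge-\ell/8\}$. For $R$ large, $\partial_uf_1\ge1/4$ and $\partial_{uu}f_1>0$ on $\K$, because $F''\ge\kappa_0(1+R)^{-3/2}\gg R^{-2}$.

\begin{proof}[Proof of Proposition \ref{prop:system}, (1) and (3)]
Since $\partial_vf_1\cdot G_u\equiv0$, the eigenvalues are $\lambda_1=G_v$ and $\lambda_2=\partial_uf_1$. For $v\ge-\ell/6$ we have $r_1=(0,1)$, $\lambda_2=c(u)$, and $r_2=(1,G_u/(c-G_v))$. For $v\le-\ell/8$ we have $r_2=(1,0)$, $\lambda_1=G_0'(v)$, and $r_1=(\partial_vf_1/(G_0'-\partial_uf_1),1)$. Thus $r_1\cdot\nabla\lambda_1=G_{vv}<0$ and $r_2\cdot\nabla\lambda_2=\partial_{uu}f_1>0$ everywhere.

On the horizontal sides of $\K$ we have $G_u=0$, and on the vertical sides $\partial_vf_1=0$. So the normals to the sides are left eigenvectors, and $\K$ is invariant by \cite{CCS77}. Let $y$ be constant along the integral curves of $r_2$, with $y(1,v)=v$. Let $z$ be constant along those of $r_1$, with $z=u$ for $v\ge-\ell/6$. Then $y_v>0$, $z_u>0$, and $y=v$ for $v\le-\ell/8$. Hence $(z,y)$ is a diffeomorphism of $\K$ onto itself.
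\end{proof}

Because $g'=-c\psi'$, in $\Z$ we have $r_2=(1,a\psi'(u))$, and the system takes the diagonal form
\begin{equation}\label{eq:diag}
u_t+c(u)u_x=0,\qquad\psi(u)\,a_t-\big(g(u)+\eps a\big)a_x=0 .
\end{equation}

\subsection{Entropies}
Let $\psi_0(u)=\psi(1)+\psi'(1)(u-1)$ and $\Psi=(\psi_0-\psi)_+$. The functions $\Psi$ and $\psi+\Psi$ are smooth and convex, and $\Psi=0$ for $u\le1$. For $\xi\in(-1,0]$ set
\[
k_\xi=\big(v-\xi\psi(u)\big)_+,\qquad q_\xi=\mathbf 1_{\{v>\xi\psi(u)\}}\big(G(u,v)-G(u,\xi\psi(u))\big).
\]

\begin{lemma}\label{lem:ent}
\begin{enumerate}
\item If $\gamma''>0$, there is a convex entropy equal to $\gamma(u)$ on $\K^+$.
\item If $e''>0$, there is a uniformly convex entropy equal to $e(v)$ on $\K^+\cap\{u=1\}$.
\item In an open set where an entropy solution takes values in $\K^+$, it satisfies the entropy inequalities for all convex functions of $u$, and for $k_\xi+|\xi|\Psi(u)$. The flux of $k_\xi$ is $q_\xi$.
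\end{enumerate}
\end{lemma}

Part (2) contains Proposition \ref{prop:system} (2).

\begin{proof}
By the compatibility condition for $q$, a function $\eta$ is an entropy on $\{v\ge-\ell/6\}$ if and only if $r_2\cdot\nabla\eta_v=0$. It is an entropy on $\{v\le-\ell/8\}$ if and only if $r_1\cdot\nabla\eta_u=0$. Fix a smooth $e_0(v)$ which vanishes for $v\ge-\ell/8$ and has $e_0''>0$ for $v<-\ell/8$. It is a convex entropy.

\textbf{1.} The function $\eta_\gamma=\gamma(-R)+\int_{-R}^u\gamma'(z(u',v))\,du'+Ce_0(v)$ is an entropy with $\partial_{uu}\eta_\gamma>0$. It equals $\gamma(u)+Ce_0(v)$ for $v\ge-\ell/6$. For $C$ large it is convex also where $v\le-\ell/6$.

\textbf{2.} The function $\int_{-\ell/8}^ve'(y(u,v'))\,dv'$ is an entropy, uniformly convex in $v$ and independent of $u$ for $v\le-\ell/8$. Adding a large multiple of $\eta_\gamma$, with $\gamma=u^2$, makes it uniformly convex. A further constant gives the required values.

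\textbf{3.} For functions of $u$ use (1) and approximation. Next, average $k_\xi+|\xi|\Psi$ in $\xi$ against a smooth density supported in $(-1,0)$, and add $\delta u^2$. The result has the form $K+\gamma(u)$ with $\gamma''>0$. Here $K$ is smooth and supported in $\Z$, and $K_v$ is a function of $a$, so $K$ is an entropy. Its flux is the average of $q_\xi$. The entropy $K+\eta_\gamma$ is convex outside $\K^+$, where $K=0$. It is convex on $\K^+$ because
\[
k_\xi+|\xi|\Psi=\max\big\{|\xi|\Psi,\ v+|\xi|(\psi+\Psi)\big\}.
\]
Now let the density concentrate and $\delta\to0$.
\end{proof}

\subsection{The large shock}
Its left state will belong to
\[
\mathcal L=\big\{|u-\ell|\le1,\ -\ell\le v\le-\ell/2,\ G_0(v)\le1\big\}.
\]
On $\mathcal L$ the system decouples: $f=(F(u)-F(\ell),G_0(v))$. For $U^-\in\mathcal L$ and $v>v^-$, the quotient
\begin{equation}\label{eq:W}
W(U;U^-)=\frac{G(u,v)-G_0(v^-)}{v-v^-}\in\Big[-\frac2\ell,\frac{90}\ell\Big]
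\end{equation}
is strictly decreasing in $v$, from $G_0'(v^-)$ to $-G_0(v^-)/|v^-|$. It does not depend on $u$ when $v\le-\ell/8$ or $v=0$.

\begin{lemma}\label{lem:shock}
If $U^-\in\mathcal L$ and $U^+\in\K^+$ satisfy the Rankine--Hugoniot conditions, they form a Lax 1-shock which dissipates every convex entropy.
\end{lemma}

\begin{proof}
The speed is $s=W(U^+;U^-)$, and the Lax inequalities follow from \eqref{eq:G1} and \eqref{eq:W}. For $s'\in[s,G_0'(v^-))$ we solve
\[
W(U;U^-)=s',\qquad f_1(U)-f_1(U^-)=s'(u-u^-).
\]
For each $v$ the second equation has exactly one solution $u\in[-R,R]$, as $R$ is large. If $s'$ exceeds the value of $W$ at $v=-\ell/8$, the first equation determines $v$ and then the second determines $u$. Otherwise the second determines $u$, since $f_1=F$ on $\K^+$, and then the first determines $v\in[-\ell/8,0]$. We obtain a curve from $U^-$ to $U^+$ with decreasing speed, and (P4) applies.
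\end{proof}

\section{Localization of the Large Shock}\label{sec:front}

\begin{lemma}\label{lem:front}
Let $\bar U=(\bar u,\bar v)$ be a Lipschitz solution on $[t_1,t_2]\times\R$ with values in $\mathcal L$. Let $\wt U=(\wt u,\wt v)$ be an entropy solution whose datum at time $t_1$ equals $\bar U(t_1)$ for $x<x_1$ and lies in $\K^+$ for $x>x_1$. Then there is a Lipschitz curve $\wt X$ with $\wt X(t_1)=x_1$ such that
\[
\wt U=\bar U\quad\text{for }x<\wt X(t),\qquad\wt U\in\K^+\quad\text{for }x>\wt X(t).
\]
Its speed $\wt s=\wt X'$ lies in $[-2/\ell,90/\ell]$, and $\wt s\ge0$ if $\bar v\equiv-\ell$.
\end{lemma}

\begin{proof}
\textbf{1.} For $\xi\le-\ell/2$ the function $(\xi-v)_+$ is a limit of smooth convex entropies. Apply (P3) with $\bar\xi=\bar v$ and $\lambda=G_0'(\xi)$. The right hand side vanishes, and so does $(\bar v-\wt v)_+$ at time $t_1$. Hence $\wt v\ge\bar v$.

\textbf{2.} Let $V$ be the Lipschitz function with
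\[
V_x=\wt v-\bar v\ge0,\qquad V_t=G_0(\bar v)-G(\wt U)=-WV_x,\qquad V(t_1,x_1)=0,
\]
where $W=W(\wt U;\bar U)$. By \eqref{eq:W}, $V$ is nonincreasing along lines of speed $-2/\ell$ and nondecreasing along lines of speed $90/\ell$. When $\bar v\equiv-\ell$ we can replace $-2/\ell$ by $0$. At time $t_1$, $V=0$ for $x\le x_1$ and $V>0$ for $x>x_1$. Thus $V\ge0$ and $\{V=0\}=\{x\le\wt X(t)\}$, with $\wt X$ as in the statement.

\textbf{3.} For $x<\wt X(t)$ we have $\wt v=\bar v$. Since $G_u=0$ and $\partial_uf_1\ge1/4$ on the segment from $\bar U$ to $\wt U$, integration in $u$ gives $q(\wt U;\bar U)\ge\frac14\eta(\wt U|\bar U)$. As $\wt s<1/4$, no relative entropy enters this region through $\wt X$. By (P1), $\wt U=\bar U$ there.

\textbf{4.} By concavity of $G_0$, the flux $q_0$ of the entropy $e_0$ satisfies, at $\wt v\le -\ell/8$,
\[
q_0=\int_{\wt v}^{-\ell/8}|e_0'|\,G_0'\le G_0'(\wt v)\,e_0\le We_0 .
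\]
Hence, with $\chi(V)=\min\{V,1\}$,
\[
\partial_t\big(\chi(V)e_0(\wt v)\big)+\partial_x\big(\chi(V)q_0(\wt v)\big)\le\chi'(V)\,V_x\,(q_0-We_0)\le0 .
\]
The density $\chi(V)e_0(\wt v)$ vanishes at time $t_1$, and $|q_0|\le Ce_0$. So it vanishes at all times, which means $\wt v\ge-\ell/8$ on $\{V>0\}$.
\end{proof}

We record the boundary relations on $\wt X$. On its right, $\wt u$ is a Kru\v zkov solution with flux $F$, by Lemma \ref{lem:ent}. So it has a strong trace $\wt u_b(t)$, and conservation gives
\begin{equation}\label{eq:ub}
F(\wt u_b)-f_1(\bar U)=\wt s\,(\wt u_b-\bar u),
\end{equation}
with $\bar U$ evaluated at $(t,\wt X(t))$. This equation determines $\wt u_b<\bar u$ as a decreasing function of $\wt s$.

We do not need a trace for $\wt v$. By conservation, its inflow is $G_0(\bar v)-\wt s\bar v$. By \eqref{eq:G1}, $v\mapsto G(u,v)-\wt sv$ is decreasing on $\K^+$. Therefore, with $v^\circ=\xi\psi(u)$,
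\[
q_\xi-\wt sk_\xi=\min\big\{0,\ G(u,v)-\wt sv-(G(u,v^\circ)-\wt sv^\circ)\big\}.
\]
Passing to weak limits we obtain, for constant or Lipschitz $\xi$,
\begin{equation}\label{eq:inflow}
\text{inflow of }k_\xi(\wt U)\le\min\{0,j\},\qquad j\doteq G_0(\bar v)-\wt s\bar v-G\big(\wt u_b,\xi\psi(\wt u_b)\big)+\wt s\,\xi\psi(\wt u_b).
\end{equation}
Here $j$ is the inflow of the entropy $v-\xi\psi(u)$.

\section{A Solution Which Is Not $BV$}\label{sec:A}

In this section we prove Theorem \ref{thm:A}.

\subsection{A degenerate shock}
For $v^*\in[-\ell,-\ell/2]$ let $a_0=v^*/\psi_0(\ell)$, which lies in $(-1,0)$ because $\psi'(1)>4$. As $v^*$ crosses this interval, $G_0(v^*)$ goes from $0$ to $30$, while $0<G(1,a_0\psi(1))\le1/4$. So we can fix $v^*\in(-\ell,-\ell/2)$ with
\[
G_0(v^*)=G\big(1,a_0\psi(1)\big).
\]
The state $U^*=(\ell,v^*)$ is interior to $\mathcal L$, and $f(U^*)=f(1,a_0\psi(1))$. Set $\kappa=-a_0\psi'(1)>0$, and consider the conserved quantity $w$ and its flux $h$:
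\[
w=v-a_0\psi_0(u)=v-v^*+\kappa(u-\ell),\qquad h=G-G_0(v^*)+\kappa f_1 .
\]
The segment $I=\{(u,a_0\psi(u)):u\in J\}$ is an integral curve of $r_2$ on which $w=0$. Hence $h$ is constant on $I$, and its value at $u=1$ is zero. Thus
\begin{equation}\label{eq:wh}
w=h=0\qquad\text{on }I\text{ and at }U^* .
\end{equation}
It follows that $U^*$ is joined to every point of $I$ by a shock, with speed $F(u)/(u-\ell)$. Let $u_c$ be the midpoint of $J$. We take $U^-=U^*$ and $U^+=(u_c,a_0\psi(u_c))$.

\subsection{Construction of the solution}
\textbf{1.} Let $\omega_n=\frac14|J|\,10^{-3n}$ and $p_n=10^{-9n}$. Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[1,\infty)$, and $0\le\chi'\le2$. For a sequence $0<t_n\uparrow T$, to be chosen below, set
\[
\beta(t)=u_c+\sum_{n\ge1}\omega_n\,\chi\Big(\frac{t-t_n}{p_n}\Big)\sin\frac t{p_n}.
\]
This function is continuous on $\R$ and smooth for $t<T$, with values in the interior of $J$. For each $n$,
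\begin{equation}\label{eq:lac}
\text{the terms before the $n$-th sum to a }\tfrac{\omega_n}{100p_n}\text{-Lipschitz function, those after it to at most }\tfrac{\omega_n}{100}
\end{equation}
in absolute value.

\textbf{2.} Let $\rho(t)$ be small, smooth and positive on $[0,T)$, and zero for $t\ge T$. We want a shock $x=X(t)$, with $X(0)=0$, whose right state is $(\beta,a_0\psi(\beta))$ and whose left state is $(\ell+\rho,v^*+\hat\rho)$. By \eqref{eq:wh}, the Rankine--Hugoniot conditions for $u$ and $w$ are
\begin{gather*}
X'=\frac{F(\beta)-F(\ell+\rho)+F(\ell)}{\beta-\ell-\rho},\\
G_0(v^*+\hat\rho)-G_0(v^*)-X'\hat\rho=-\kappa\big(F(\ell+\rho)-F(\ell)-X'\rho\big).
\end{gather*}
The first defines $X$, and $|X'|\le2/\ell$. Since $c(\ell)>G_0'(v^*)\ge30/\ell$, the second defines $\hat\rho=\rho\,Z(\beta,\rho)$ with $Z$ smooth and $Z<-\kappa$. In particular, the left state satisfies
\begin{equation}\label{eq:wneg}
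w=\hat\rho+\kappa\rho<0\quad\text{for }t<T,\qquad h=X'w .
\end{equation}

\textbf{3.} On $\mathcal L$ the system consists of two scalar laws, and both characteristic speeds exceed $X'$. For each law, trace the characteristics from $(t,X(t))$, $0\le t\le T$, back to time zero. If $\rho$ and $\hat\rho$ are small in $C^1$, the foot is a decreasing bi-Lipschitz function of $t$, smooth for $t<T$. This defines the initial values on an interval $[y,0]$. We extend them by the corresponding component of $U^*$ for $x<y$.

Take $\rho=\sum_i\eps_i\chi_i$, where $(\chi_i)$ is a smooth, locally finite partition of unity on $[0,T)$ and $\eps_i>0$. On the support of each $\chi_i$ all derivatives of $\beta$ are bounded. So, if the $\eps_i$ are small enough, the initial values differ from $U^*$ by a function which is smooth on $(-\infty,0]$ and as small as we like in $C^{N+1}$. Extend it to $\varphi\in C_c^\infty(\R;\R^2)$ with the same smallness.

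The datum $U^*+\varphi$ then has a smooth solution $\bar U$ on $[0,T]\times\R$, with values in $\mathcal L$. It takes the prescribed values on $X$, and $\bar U(T,x)=U^*$ for $x\le X(T)$.

\textbf{4.} For $x<X(t)$ put $U=\bar U$ if $t\le T$, and $U=U^*$ if $t\ge T$. For $x>X(t)$ let $u$ be the Kru\v zkov solution of $u_t+F(u)_x=0$ with datum $u_c$ and trace $\beta$, and put $v=a_0\psi(u)$.

In this region $U$ takes values in the segment $I$, so $w=h=0$. A convex entropy restricted to $I$ is a convex function of $u$, and its flux restricts to the corresponding scalar flux. Hence $U$ satisfies all entropy inequalities for $x>X(t)$. Across $X$ they hold by Lemma \ref{lem:shock}. So $U$ is a global entropy solution.

\subsection{The total variation}
Extend $X$ linearly to negative times, where $\beta=u_c$, and fix $t>0$. By (P2), $u(t,x\pm)=\beta(\tau^\pm(x))$, where
\[
x=X(\tau^\pm)+c(\beta(\tau^\pm))\,(t-\tau^\pm)
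\]
and $\tau^\pm$ are the one-sided limits of a nonincreasing function of $x$. Let $\mathcal T\subset(-\infty,t)$ be the set of these times. The variation of $u(t,\cdot)$ on $x>X(t)$ equals the variation of $\beta$ along $\mathcal T$. In particular it is finite for $t<T$.

The endpoints $\tau_1<\tau_2$ of a gap of $\mathcal T$ correspond to the same $x$. Since $c(\beta)-X'\ge1/2$, subtracting the two relations gives
\[
\tau_2-\tau_1\le C_1(t-\tau_2)\,|\beta(\tau_2)-\beta(\tau_1)|,\qquad C_1=2\max_JF''.
\]
Let $\theta=1/(100C_1)$ and $d_n=\theta p_n/\omega_n$. If the gap meets $[t-d_n,t]$, then by \eqref{eq:lac}
\[
\tau_2-\tau_1\le\frac{p_n}{100\,\omega_n}\Big(\frac{\omega_n}{100\,p_n}(\tau_2-\tau_1)+3\omega_n\Big),\qquad\text{so}\qquad\tau_2-\tau_1\le\frac{p_n}{10}.
\]

Suppose now that $t-d_n\ge t_n+p_n$. Each extremal point of $\sin(\tau/p_n)$ in $[t-d_n,t-d_n/2]$ is within $p_n/10$ of a point of $\mathcal T$. By \eqref{eq:lac}, the values of $\beta$ at two consecutive such points differ by at least $\omega_n$. Since $d_n/p_n\to\infty$, for $n\ge n_0$ there are at least $d_n/(10p_n)$ consecutive pairs inside the interval. Together they contribute at least $\theta/10$ to the variation. The intervals $[t-d_n,t-d_n/2]$ are disjoint, so
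\[
\TV u(t)\ge\frac\theta{10}\,\#\big\{n\ge n_0:\ t_n+p_n+d_n\le t\big\}.
\]
The constants $\theta,n_0$ do not depend on $(t_n)$, and $p_n+d_n\to0$. If $t_n\uparrow T$ slowly enough, the right hand side is at least $\Theta(t)$ for $t<T$ close to $T$, and infinite for $t\ge T$. This proves (2) and (3) of Theorem \ref{thm:A}. For $t\le T$ all the variation lies in a fixed bounded interval, so the last assertion of the theorem will follow from (1).

\subsection{Uniqueness}
Let $\wt U$ be an entropy solution with the same datum, and let $\wt X$ be given by Lemma \ref{lem:front}. By (P1), $\wt U=U^+$ for large $x$. Suppose that $\wt U=U$ up to a time $t_0<T$, so that $\wt X(t_0)=X(t_0)$.

\textbf{1.} By \eqref{eq:wneg}, near $(t_0,X(t_0))$ we have $w(\bar U)<0$. There the function $\bar s=h(\bar U)/w(\bar U)$ is smooth, and $X'=\bar s(t,X)$. The solution of \eqref{eq:ub} with speed $\bar s$ is close to $\beta(t_0)$, hence lies in $J$. We work on a short interval $[t_0,t_0+\tau]$ and evaluate $\bar U$ and $\bar s$ on $\wt X$. By conservation,
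\begin{equation}\label{eq:winflow}
\text{inflow of }w(\wt U)=h(\bar U)-\wt s\,w(\bar U)=|w(\bar U)|\,(\wt s-\bar s).
\end{equation}

\textbf{2.} Consider $E=k_{a_0}+|a_0|\Psi(u)$, which is dissipated for $x>\wt X(t)$ by Lemma \ref{lem:ent}. We have
\[
w=\big(v-a_0\psi(u)\big)+|a_0|(\psi_0-\psi)(u).
\]
Hence $E\ge\max\{w,0\}$, and $E=0$ on $I$.

If $\wt s\ge\bar s$, then $\wt u_b\le1$ by the monotonicity in \eqref{eq:ub}. So $\Psi$ does not contribute to the inflow of $E$, which is at most $0$ by \eqref{eq:inflow}. If $\wt s<\bar s$, then $\wt u_b\ge u_1$, and on $[u_1,\infty)$ we have $\Psi=\psi_0-\psi$. By \eqref{eq:inflow}, the inflow of $E$ is then at most that of $w$. Integrating over $x>\wt X(t)$,
\[
0\le\int_{\wt X(t)}^\infty E(\wt U)\,dx\le-\int_{t_0}^t|w(\bar U)|\,(\bar s-\wt s)_+\,dt' .
\]
Therefore $\wt s\ge\bar s$ almost everywhere, and $w(\wt U)\le0$ for $x>\wt X(t)$.

\textbf{3.} Now \eqref{eq:winflow} gives
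\[
0\ge\int_{\wt X(t)}^\infty w(\wt U)\,dx=\int_{t_0}^t|w(\bar U)|\,(\wt s-\bar s)\,dt'\ge0 .
\]
So $w(\wt U)=0$ for $x>\wt X(t)$, and $\wt X'=\bar s(t,\wt X)$. Uniqueness for this ordinary differential equation gives $\wt X=X$, and then $\wt u_b=\beta$ by \eqref{eq:ub}. By (P2), $\wt u=u$, and $w=0$ gives $\wt v=v$. Thus $\wt U=U$ up to time $t_0+\tau$, and Theorem \ref{thm:A} is proved. \qed

\section{Blow-up with Stable Shocks}\label{sec:B}

In this section we prove Theorem \ref{thm:B}. We use the time interval $[-2,0]$, so that the blow-up point is the origin. The left state of the large shock is $U_L=(\ell,-\ell)$, and $f(U_L)=0$.

\subsection{The states behind the large shock}
For $u\in[0,1]$ set $s(u)=F(u)/(u-\ell)$. Then $0\le s\le\sigma/\ell$ and $s'<0$. A state $(u,\alpha\psi(u))\in\Z$ is joined to $U_L$ by a shock, of speed $s(u)$, if
\begin{equation}\label{eq:alpha}
(g+s\psi)\,\alpha+\tfrac\eps2\alpha^2+s\ell=0 .
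\end{equation}
Up to sign, the Majda determinant of this shock is $D=\alpha\psi+\ell+\alpha\psi'\,(\ell-u)$.

\begin{lemma}\label{lem:alpha}
For $\eps$ small, \eqref{eq:alpha} has a smooth solution $\alpha:[0,1]\to(-1,0]$ with $\alpha(1)=0$, $\alpha'>0$ and $D>0$. Its $C^1$ norm is bounded independently of $\eps$.
\end{lemma}

\begin{proof}
By the implicit function theorem it suffices to consider $\eps=0$. Using $g'=-c\psi'$ we find
\[
\alpha=\frac{\ell F}{(\ell-u)g-F\psi},\qquad\alpha'=\frac{\ell\,\big(c\,(\ell-u)+F\big)(g+F\psi')}{\big((\ell-u)g-F\psi\big)^2},\qquad D=\frac{\ell\,(g+F\psi')}{g+s\psi}.
\]
On $[0,1]$ we have $(g+F\psi')'=F\psi''\le0$, so $g+F\psi'\ge g(1)=1/4$. Finally $\alpha(0)>-\sigma/20$.
\end{proof}

\subsection{Construction of the solution}
\textbf{1. The shocks.} Let $\beta:[-1,0)\to[0,1]$ satisfy $\beta(t/8)=\beta(t)$. On $[-1,-\frac18)$ take $\beta$ smooth and nonincreasing, with $\beta=1$ on $[-1,-\frac15]$ and $\beta=0$ on $[-\frac16,-\frac18)$. The large shock will be
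\[
S:\quad x=X(t)=-\int_t^0s(\beta(t'))\,dt',\qquad-1\le t<0 .
\]
Note that $X(t/8)=X(t)/8$. Let $\Sigma_k$ be the line of speed $\sigma$ issuing from $S$ at time $-8^{-k}$, so that $\Sigma_k=8^{-k}\Sigma_0$. For $k\ge1$ it will be a 2-shock, with $u=1$ on its left and $u=0$ on its right. The line $\Sigma_0$ is only auxiliary.

Let $\Omega$ be the part of $[-2,0]\times\R$ to the right of the following curve. For $t\le-1$ it is the line of speed $\lambda_1(1,0)$ which reaches $S$ at time $-1$. For $-1\le t\le-\frac18$ it is $S$, and for $t\ge-\frac18$ it is $\Sigma_1$.

In $\Omega$ let $u=\beta(\tau)$ on the line of speed $c(\beta(\tau))$ issuing from $(\tau,X(\tau))$, for $\tau\in[-\frac15,-\frac16]$. These lines spread out, since $\beta$ is nonincreasing. Put $u=1$ to their right and $u=0$ to their left. Up to time $0$ they stay strictly between $\Sigma_1$ and $\Sigma_0$, because
\[
\tfrac45<\sigma,\qquad\tfrac16>\tfrac\sigma8+\tfrac{\sigma}{24\ell}.
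\]
Thus $u$ is a smooth solution of $u_t+F(u)_x=0$ in $\Omega$.

\textbf{2. A change of coordinates.} Since $g'=-c\psi'$, there is a function $m$ on $\Omega$ with
\[
m_x=\psi(u),\qquad m_t=g(u),\qquad m(-1,X(-1))=0 .
\]
In the coordinates $(t,m)$, the second equation in \eqref{eq:diag} is Burgers' equation
\begin{equation}\label{eq:burgers}
a_t-\eps a\,a_m=0 .
\end{equation}
The domain becomes $\{m\ge M(t)\}$. Here $M=0$ for $t\le-1$, $M'=g(\beta)+s(\beta)\psi(\beta)\ge\frac14$ on $S$, and $M'=P_-$ on $\Sigma_1$. Let $m_1=M(-\frac18)$. We parametrize both $\Sigma_0$ and $\Sigma_1$ by $r\in[0,1]$:
\[
\Sigma_0:\ (t,m)=(r-1,\ P_+r),\qquad\Sigma_1:\ (t,m)=\big(\tfrac{r-1}8,\ m_1+\tfrac{P_-}8r\big).
\]
As $\Sigma_1$ lies to the left of $\Sigma_0$ at time $0$, we have $m_1+P_-/8<P_+$.

Across a 2-shock from $u=1$ to $u=0$, let $a$ and $\iota(a)$ be the values of $v/\psi(u)$ on the left and on the right. The Rankine--Hugoniot condition for $v$ is
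\begin{equation}\label{eq:iota}
P_-\,\iota(a)+\tfrac\eps2\iota(a)^2=P_+\,a+\tfrac\eps2a^2 .
\end{equation}
For $\eps$ small, $\iota$ maps $[-1,0]$ into itself, $\iota(0)=0$, and $\iota'$ is close to $1/A$.

\textbf{3. Solving backward in time.} We prescribe $a$ on the left boundary of $\Omega$ for $t\geq-1$:
\begin{itemize}
\item on $S$, $a=\alpha(\beta(t))$;
\item at the corner $t=-\frac18$, $a$ takes all values from $\alpha(0)$ up to $0$;
\item on $\Sigma_1$, $a=b(r)$, where $b:[0,1]\to(-1,0]$ is Lipschitz and $b(0)=b(1)=0$.
\end{itemize}
These data form a Lipschitz curve $\mu\mapsto(t(\mu),a(\mu))$ with $t'\ge0$. The backward characteristics are
\[
m(\mu,t)=M(t(\mu))+\eps a(\mu)\,(t(\mu)-t),\qquad-2\le t\le t(\mu).
\]
Suppose that $a'\ge-Lt'$ for some $L$ independent of $\eps$. Then for $\eps$ small
\begin{equation}\label{eq:jac}
\partial_\mu m=(M'+\eps a)\,t'+\eps a'\,(t(\mu)-t)\ge\tfrac18t'+\eps\,(a')_+\,(t(\mu)-t).
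\end{equation}
So the characteristics do not cross. Setting $a=0$ to the right of the last one, we obtain a solution of \eqref{eq:burgers} in $\Omega$. It is Lipschitz away from the corner, where a compression wave focuses, and its variation in $x$ is bounded uniformly in $t$.

\textbf{4. Closing the cycle.} We need the value of $a$ at the point $r$ of $\Sigma_0$ to satisfy
\begin{equation}\label{eq:fix}
\iota(a)=b(r)\qquad\text{for all }r\in[0,1].
\end{equation}
The characteristic with value $a$ through $(t,m)$ meets $\Sigma_0$ at $r=(m+\eps a(t+1))/(P_++\eps a)$.

Consider first the characteristics from $S$ and from the corner, which do not involve $b$. By \eqref{eq:jac}, along them the pair $(r,\iota(a))$ describes the graph $\Gamma$ of a Lipschitz function on $[0,m_1/P_+]$. This function vanishes at both endpoints, and near $r=0$. Its slope lies in some interval $[-L_0,L_1]$, where $L_0$ does not depend on $\eps$.

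A characteristic leaving the point $r$ of $\Sigma_1$ with value $a$ produces the pair
\[
\mathcal P(r,a)=\Big(\frac{m_1+P_-r/8+\eps a\,(7+r)/8}{P_++\eps a},\ \iota(a)\Big).
\]
On $[0,1]\times[-1,0]$ its differential has the form
\[
D\mathcal P=\begin{pmatrix}p&\pi\\0&\iota'\end{pmatrix},\qquad p=\frac A8+O(\eps),\qquad0\le\pi\le C\eps,\qquad\iota'=\frac1A+O(\eps).
\]
Indeed, $\pi$ equals $\eps/(P_++\eps a)$ times the travel time from $\Sigma_0$ to $\Sigma_1$. By \eqref{eq:A},
\[
A^2>8 ,
\]
and this is the inequality on which the construction rests. It allows us to fix $\eps$ so small that $\iota'\le p-\pi L_0$, in addition to the previous requirements. A direction of slope $k\in[-L_0,L_1]$ is mapped by $D\mathcal P$ to one of slope $\iota'k/(p+\pi k)$, which is again in $[-L_0,L_1]$. So all the curves $\mathcal P^i(\Gamma)$, $i\ge0$, are graphs with slope in this interval.

On the line $a=0$, $\mathcal P$ is the affine map $r\mapsto m_1/P_++Ar/8$. It is a contraction, and its fixed point $r_*$ is less than $1$ because $m_1+P_-/8<P_+$. The graphs $\mathcal P^i(\Gamma)$ therefore lie over consecutive intervals which fill $[0,r_*)$, and they vanish at the endpoints. Let $b$ be the function they define, with $b=0$ on $[r_*,1]$. Then $b$ is Lipschitz, $b'\ge-L_0$, and \eqref{eq:fix} holds.

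\textbf{5. The solution.} Put $U=(u,a\psi(u))$ in $\Omega$. Let $\Omega_0$ be the part of $\Omega\cap\{t\ge-1\}$ to the left of $\Sigma_0$. On $8^{-k}\Omega_0$, $k\ge1$, put $U(t,x)=U(8^kt,8^kx)$. To the left of $S$ put $U=U_L$.

It remains to define $U$ to the left of $\Omega$ for $t<-1$. By the choice of $n$ in \eqref{eq:ode}, the integral curve of $r_1$ through $U_L$ ends at $(1,0)$, and $\lambda_1$ strictly decreases along it. We use the corresponding compression wave centered at $(-1,X(-1))$, with the constant $U_L$ on its left. It joins $\Omega$ along the characteristic $m=0$, on which $U=(1,0)$. Thus $U(-2,\cdot)$ is Lipschitz, and it is locally constant outside a bounded interval.

\textbf{6. Admissibility.} The curve $S$ is an admissible Lax shock, by \eqref{eq:alpha} and Lemma \ref{lem:shock}. On $\Sigma_k$, $k\geq1$, the Rankine--Hugoniot conditions hold by \eqref{eq:iota} and \eqref{eq:fix}, and $\lambda_1<c(0)<\sigma<c(1)$.

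To check the entropy inequalities on $\Sigma_k$, let $(0,v_r)$ be the right state. For $u\in(0,1]$ let $\sigma(u)=(F(u)-F(0))/u$, which is increasing in $u$. The equation
\[
\sigma(u)\,v-G(u,v)=\sigma(u)\,v_r-G(0,v_r)
\]
has exactly one solution $v\in[-\ell/8,0]$. Indeed, its left hand side increases from a value below $-\ell/8$ to $0$, and its right hand side lies in $[-22,0]$. This gives a curve from the right state to the left state with increasing speed, and (P4) applies. So $U\in C([-2,0];\mathbf L^1_{loc})$ is an entropy solution.

The Majda determinant is $\pm D(\beta)$ on $S$. On $\Sigma_k$ it is $\pm1$, since $r_1=(0,1)$. This proves (2) of Theorem \ref{thm:B}.

For $-8^{-k}\le t<-8^{-k-1}$, the function $U(t)$ contains $k$ shocks across which $u$ jumps by $1$, and each region between shocks carries bounded variation. Hence $k\le\TV U(t)\le C(k+1)$. At time $0$ we have $u(0,x/8)=u(0,x)$ for small $x>0$, and each of the values $0$ and $1$ is taken on intervals. This proves (3).

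\subsection{Uniqueness}
Let $\wt U$ be an entropy solution with the same datum. By (P1), $\wt U=U$ up to time $-1$. From that time on we apply Lemma \ref{lem:front} with $\bar U\equiv U_L$. We get $\wt s\ge0$ and $F(\wt u_b)=\wt s(\wt u_b-\ell)$, so $\wt u_b\le1$. By the maximum principle $\wt u\le1$ for $x>\wt X(t)$. There $\Psi(\wt u)=0$, so each $k_\xi$ is dissipated.

Suppose that $\wt U=U$ up to a time $t_0\in[-1,0)$. We take $\tau$ small, so that $(t_0,t_0+\tau]$ contains none of the times $-8^{-k}$. In Steps 1 and 2 we prove that $\wt X=X$ on $[t_0,t_0+\tau]$. In both steps we integrate over the region between $\wt X$ and a line which starts slightly to the right of $X(t_0)$ and moves left at a large speed. This line contributes no inflow.

\textbf{1.} Let $t_0=-8^{-k}$. Since $b=0$ near $r=0$, we have $v(t_0,\cdot)=0$ in a right neighborhood of $X(t_0)$. The density $-\wt v$ is nonnegative and conserved, its flux is bounded by $20|\wt v|$, and its inflow is $-\ell\wt s\le0$. So $\wt s=0$, and $\wt X=X$ because $X'=s(1)=0$.

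\textbf{2.} Otherwise, $U$ is Lipschitz to the right of $S$ near $(t_0,X(t_0))$. In this step we extend $U=(u,v)$ and $a=v/\psi(u)$ to the left of $S$ by their right traces, constantly in $x$. For constants $\Lambda\ge2$ and $\theta>0$ set
\[
E=\Lambda\,k_a(\wt U)+Y+\theta\,|\wt u-u|,\qquad Y=-(\wt v-v)+a\psi'(u)\,(\wt u-u).
\]
Since $a\le0$ and $\psi$ is convex on $(-\infty,1]$, we have $Y\ge-(\wt v-a\psi(\wt u))$. Hence
\[
E\ge|\wt v-a\psi(\wt u)|+\theta|\wt u-u|\ge c_0\,|\wt U-U|
\]
for some $c_0>0$. Each term of $E$ has a flux bounded by $C|\wt U-U|$, and a production at most $C|\wt U-U|+C\mathbf 1_{\{x<X(t)\}}$. For $Y$ this follows from the two conservation laws, and for $|\wt u-u|$ from Kru\v zkov's inequality. For $k_a$ it follows from (P3), with $\lambda=-(g(\wt u)+\eps\xi)/\psi(\wt u)$, and from \eqref{eq:diag}.

We now compute the inflows. Up to errors $C|\wt X-X|$, we may replace $U$ on $\wt X$ by its right trace on $S$, which is $(\beta,\alpha(\beta)\psi(\beta))$. Write $s=s(\beta)=X'$. By the Rankine--Hugoniot conditions for $U$ and $\wt U$, the inflow of $\wt U-U$ is $(\wt s-s)(U-U_L)$. Therefore
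\[
\text{inflow of }Y=-(\wt s-s)\,D(\beta),\qquad\text{inflow of }|\wt u-u|=|\wt s-s|\,(\ell-\beta).
\]
By \eqref{eq:inflow} the inflow of $k_a$ is at most $0$.

If $\wt s<s$ we can say more. Then $\wt u_b\in(\beta,1]$ and $\wt s=s(\wt u_b)$. By \eqref{eq:alpha}, the number $j$ in \eqref{eq:inflow} is the increment of $v\mapsto G(\wt u_b,v)-\wt sv$ from $\alpha(\beta)\psi(\wt u_b)$ to $\alpha(\wt u_b)\psi(\wt u_b)$. By \eqref{eq:G1} and Lemma \ref{lem:alpha}, $j\le-c_1(s-\wt s)$ for some $c_1>0$.

Choose $\theta=\min D/(2\ell)$, and then $\Lambda$ large. In both cases, for some $c_2>0$,
\[
\text{inflow of }E\le-c_2\,|\wt X'-X'|+C\,|\wt X-X| .
\]
Let $\mathcal E(t)$ be the integral of $E$ over the section of our region at time $t$. Then
\[
\mathcal E(t)+c_2\,|\wt X(t)-X(t)|\le C\int_{t_0}^t\big(\mathcal E+|\wt X-X|\big)\,dt',
\]
and Gronwall's lemma gives $\wt X=X$.

\textbf{3.} Now $\wt u_b=\beta$, so $\wt u=u$ by (P2). The shocks $\Sigma_k$, $k\geq1$, divide $\{x>X(t),\ t_0<t<t_0+\tau\}$ into finitely many regions, in each of which $U$ is Lipschitz. In each region $|\wt v-v|=2k_a(\wt U)-(\wt v-v)$. Since $\wt u=u$, (P3) and \eqref{eq:G1} give
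\[
\partial_t|\wt v-v|-\partial_x\big|G(u,\wt v)-G(u,v)\big|\le0 .
\]
The flux points to the left and the left boundary has nonnegative speed, so there is no inflow from the left. In particular $\wt v=v$ in the rightmost region.

Suppose that $\wt v=v$ to the right of $\Sigma_k$. Immediately to its left $\wt u=1$, so by Lemma \ref{lem:ent} (2) $\wt v$ is a Kru\v zkov solution with flux $G(1,\cdot)$. By (P2) it has a strong trace on $\Sigma_k$. The map $v\mapsto\sigma v-G(1,v)$ is strictly increasing, so the Rankine--Hugoniot condition forces this trace to be that of $v$. Hence there is no inflow from the right either, and $\wt v=v$ in the next region.

After finitely many steps $\wt U=U$ up to time $t_0+\tau$. This proves (1) of Theorem \ref{thm:B}. \qed

\end{document}
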